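# The non-equilibrium steady state of hard spheres between thermal walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $N$ hard spheres in a smooth, strictly convex container of dimension $d\ge3$, whose wall re-emits them with an arbitrary temperature profile. We prove that the dynamics exists for all time, has a unique steady state, and converges to it in total variation. The temperature differences need not be small. For almost every diameter, the result covers arbitrarily many spheres at packing fractions up to $\pi/6$ in three dimensions.

## 1. The problem and the result

Let $d\ge3$ and $N\ge2$. Let $\Omega\subset\mathbb R^d$ be a bounded convex domain with $C^\infty$ boundary of positive curvature and inward unit normal $\nu$. We consider $N$ balls of unit mass and diameter $a$, with centres $q_i\in\overline\Omega$. They move freely and collide elastically. When a centre hits $y\in\partial\Omega$, the ball is *emitted* with a fresh velocity $u$, of density proportional to
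$$(u\cdot\nu(y))_+\,e^{-|u|^2/2T(y)}.$$
Here $T$ is any measurable function with $0<\inf T\le\sup T<\infty$.

This is the standard microscopic model of a heat-conducting fluid. Existence, uniqueness and approach to the stationary state is the first problem in the list of Bonetto, Lebowitz and Rey-Bellet [BLR, §5.1].

### Previous results

- Goldstein, Lebowitz and Presutti [GLP] and Goldstein, Kipnis and Ianiro [GKI] treated these boundary conditions for classes of soft repulsive potentials. The latter obtain a unique steady state for non-constant $T$. Hard cores are not covered.
- For hard spheres, Le Bihan [LB] notes that even the existence of the process is not known. He constructs it for an energy-conserving wall instead.
- Khanin and Yarmola [KY] obtain steady states for thermostatted billiards with non-interacting particles. Eckmann and Jacquet [EJ] prove controllability for chains of rotating scatterers, leaving existence open.
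- At the level of the Boltzmann equation, unique steady states are known for small temperature variations [EGKM, Me] and, in a thermostatted model, for weak collisions [EP].

I know of no previous existence theorem for the steady state of $N\ge2$ hard spheres with non-constant $T$.

### The theorem

Fix a connected component $\mathcal C$ of $\{q\in\Omega^N:|q_i-q_j|>a\text{ for }i\ne j\}$. The constraints are
$$g_{ij}=(|q_i-q_j|-a)/\sqrt2,\qquad g_i=\operatorname{dist}(q_i,\partial\Omega).$$
A *contact* is a constraint $g_\alpha$ that vanishes. We assume:

- **(F) Fluidity.** $\mathcal C$ is invariant under relabelling of the balls. This is automatic if the configuration space is connected.
- **(J) No jamming.** At each $q\in\overline{\mathcal C}$, some $X\in\mathbb R^{dN}$ satisfies $X\cdot\nabla g_\alpha(q)>0$ for all contacts $\alpha$.

An *event* is a collision or a wall hit. A trajectory on a compact time interval, with arbitrary inward emission velocities, is *regular* if it has finitely many events, none is grazing, and the balls in an event have no other contact at that instant. Regular trajectories persist under small changes of the initial state and the emission velocities, and depend smoothly on them.

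Let $\mathcal X_0$ be the set of states $(q,v)$, $v\ne0$, from which the trajectory up to each wall hit is almost surely regular, with events at distinct times. This set has full Lebesgue measure (§2).

**Theorem.** Assume (F) and (J).

1. From every $x\in\mathcal X_0$, almost surely only finitely many events occur in any bounded time interval.
2. There is a unique stationary probability measure $\mu$ on $\mathcal X_0$. It is equivalent to Lebesgue measure, and $\int e^{\theta|v|^2}d\mu<\infty$ for some $\theta>0$.
3. From every $x\in\mathcal X_0$, the law at time $t$ converges to $\mu$ in total variation.
4. The Markov chain of states at successive wall hits is geometrically ergodic.

The hypotheses hold at fluid densities.

**Proposition 1.** (i) Given $\Omega$ and $N$, for almost every $a$ all components satisfy (J).

(ii) Fix $a$, $\varepsilon>0$ and the shape of $\Omega$. If $\Omega$ is large enough and $Na^d\le(1-\varepsilon)|\Omega|$, some component satisfies (F).

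*Proof.* (i) If (J) fails at $q$, a nontrivial nonnegative combination of contact gradients vanishes. Restrict to the manifold on which the balls touching the wall stay on it. The wall gradients are independent, so $0$ is in the convex hull of the differentials of the touching pair distances $f_\alpha$. By Carathéodory's theorem we may take these differentials affinely independent.

Thus $a$ is a critical value of the common value of the $f_\alpha$, on the manifold where they agree and have affinely independent differentials. There are finitely many such manifolds, and they do not depend on $a$. Apply Sard's theorem.

(ii) Take a cubic lattice of spacing slightly above $a$, and the cubes meeting a slightly shrunken copy of $\Omega$. They lie in $\Omega$. Their edge graph is 2-connected, is not a cycle, and has at least $N+2$ vertices. A ball can slide along an edge to a vacant vertex. On such a graph these moves realise every arrangement of $N$ labelled pebbles [KMS]. ∎

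The theorem does not cover $d=2$ or flat walls, and its constants are not uniform in $N$.

### Method

The scheme resembles that of Collet and Eckmann [CE]. They replace densities by fluxes, which removes the singularity caused by slow particles. The steady state of their scatterers is then the fixed point of a positive, mass-preserving operator on a Gaussian-weighted space. They split this operator into a contraction at large momenta and a compact part.

We follow them in using a Gaussian weight, here for the wall-to-wall flux operator of the full $N$-body system, with no Boltzmann closure. Section 3 proves the contraction at large momenta. Sections 4–7 supply the smoothing at bounded momenta, which is the main difficulty because the noise acts only at the wall.

The counting arguments borrow from the perceptron convergence proof and from [BFK]. The maximal-rank argument follows Krener's accessibility theorem, and Lemma 12 is a computation of the "symmetric product" type used by Lewis and Murray. Keeping a particle near the wall by grazing emissions also appears in [BM].

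## 2. The wall chain

A *wall state* is $s=(i,q,w)$, where $q\in\overline{\mathcal C}$, $q_i\in\partial\Omega$ and $w=(v_j)_{j\ne i}$. Ball $i$ is about to be emitted. Put $H(s)=|w|^2$ and $\lambda s=(i,q,\lambda w)$. The state is *frozen* if $w=0$.

Let $\overline\Sigma$ be the set of wall states, and $\Sigma$ the subset with no other contact. Define $\Sigma_0\subset\Sigma$ in the same way as $\mathcal X_0$. Successive wall states $s_0,s_1,\dots$ form a Markov chain on $\Sigma_0$, with kernel $P$.

We use four facts.

**(a)** The number of collisions of $N$ equal balls in $\mathbb R^d$ is bounded in terms of $N$ [BFK]. This bounds the number of collisions between two wall hits.

**(b)** Let $\Omega\subset B(0,R)$. Between wall hits, $q\cdot v$ grows at rate $|v|^2$ and increases at collisions. Since $0\le|q|^2\le NR^2$, a flight between wall hits lasts at most $2R\sqrt N/|v|\le2R\sqrt N/|u|$, where $u$ is the last emission. Its conditional mean duration is therefore uniformly bounded.

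**(c)** For constant $T$, the flux measure $\pi_{\rm eq}\propto e^{-H/2T}ds$ is invariant, and singular trajectories form a null set. This is the usual invariance of the flux measure for billiards [CFS, Ch. 6]. For any $T$, the law of finitely many steps is equivalent to that for constant $T$. Hence $\Sigma_0$ and $\mathcal X_0$ have full measure and do not depend on $T$. They are invariant under scaling of velocities.

**(d)** By (J) and compactness there are $\gamma,r>0$ such that each $q^0\in\overline{\mathcal C}$ has a unit vector $X$ with
$$X\cdot\nabla g_\alpha(q)\ge\gamma\quad\text{for all contacts $\alpha$ of all $q\in\overline{\mathcal C}$ with }|q-q^0|\le r.\tag{1}$$

## 3. The gas does not heat up

Write the incoming velocity at a wall hit as $v^-=v^{\rm tan}-b\nu$, with $v^-=0$ at time $0$. Call the emission *nearly specular* if
$$u=v^{\rm tan}+\max(b,1)\,\nu+e,\qquad |e|\le\kappa/(1+|v^-|).$$

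**Lemma 2.** There are $\kappa>0$ and $n_*$ with the following property. For every $L$, if $\lambda=\sqrt{H(s)}$ is large enough, no trajectory from $s$ has its first $n_*$ emissions all nearly specular with incoming speeds at most $L$.

*Proof.* Consider such a trajectory, up to the next wall hit after these emissions. Constants $C$ do not depend on $L,\lambda,n_*$ or on small $\kappa$.

Each event changes $|v|^2$ by at most $4$, so $\lambda/2\le|v|\le2\lambda$ for large $\lambda$. Each velocity jump is $\Delta v=I\nabla g_\alpha+e$, with $e=0$ at collisions and $I\ge1$ at wall hits. Call $I$ its *size*.

Fix a time window of length $\tau=\kappa/\lambda$. For small $\kappa$, (1) gives a single $X$ such that
$$X\cdot\Delta v\ge\gamma I/2,\qquad|\Delta v|\le2I$$
throughout the window. We first bound the number of wall hits in it.

Consider a subinterval whose events involve a set $\mathcal A$ of constraints, including a wall constraint. Suppose it splits into $k$ consecutive *rounds*, each involving all of $\mathcal A$. Let $t_0$ lie between two adjacent rounds, and let $G\ge1$ be the total size of those two rounds. We claim that
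$$|v(t_0)\cdot\nabla g_\alpha(q(t_0))|\le CG\qquad(\alpha\in\mathcal A).\tag{2}$$

If $g_i\in\mathcal A$, then $|v_i|\le\min(L+2G,2\lambda)$ in the two rounds. Treating $G\le L$ and $G>L$ separately gives
$$\tau|v_i|^2\le CG\qquad\text{when }\lambda\ge9L^2.\tag{3}$$
The quantity $v\cdot\nabla g_\alpha$ is nonnegative after an $\alpha$-event in the first round, and nonpositive before one in the second. Its jumps total at most $2G$. In free flight its derivative is nonnegative for a pair and at least $-C|v_i|^2$ for a wall constraint. This proves (2).

Let $\omega(t)=v(t)-v(t_0)$. Let $W\le4\lambda$ be the supremum of $|\omega|$ on the part of the subinterval after $t_0$, and let $J_+$ be the total size on that part. Then $\gamma J_+/2\le W$.

For a pair in $\mathcal A$, write $q_{ij}=q_i-q_j$ and $v_{ij}=v_i-v_j$. The inequality $x\cdot(x+x')\ge-|x'|^2/4$ and (2) give
$$v_{ij}(t_0)\cdot q_{ij}(t)\ge-CG-C\tau W^2.$$
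For a wall constraint in $\mathcal A$, (2) gives
$$v_i(t_0)\cdot\nu(q_i(t))\ge-CG-C\tau|v_i(t_0)|\,(|v_i(t_0)|+W).$$
By (3), both right-hand sides are at least $-C(G+\kappa W)$. Also $|v(t_0)\cdot e|\le\kappa(1+W)$. Thus at every event
$$\Delta|\omega|^2=\Delta|v|^2-2v(t_0)\cdot\Delta v\le CI(G+\kappa W).$$
Summing gives $W^2\le CW(G+\kappa W)$. Fix $\kappa$ small. Then $W\le CG$ and $J_+\le CG$.

The same computation applies to the time-reversed trajectory, which has the same jumps. So the total size $J$ of the subinterval is at most $CG$. Summing over the $k-1$ adjacent pairs of rounds gives $(k-1)J\le2CJ$. Hence $k$ is bounded by a constant $k_*$.

Let $h(m)$ be the largest number of wall hits in a subinterval involving at most $m$ constraints. Cutting it into minimal rounds gives $h(m)\le(k_*+1)(h(m-1)+1)$. So each window has boundedly many wall hits.

Choose $n_*$ larger than the resulting bound for $[0,t_*]$, where $t_*=20R\sqrt N/\lambda$. Our trajectory then covers $[0,t_*]$. On this interval $q\cdot v$ increases by at least
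$$5R\sqrt N\lambda-n_*R(2L+2).$$
For large $\lambda$ this contradicts $|q\cdot v|\le2R\sqrt N\lambda$. ∎

**Proposition 3.** For small $\theta>0$, the function $\mathcal V=e^{\theta H}$ satisfies $P\mathcal V\le C\mathcal V$ and $P^{n_*}\mathcal V\le(1-\theta)\mathcal V+C$.

*Proof.* Let $B$ bound the mean of $|u|^2$. When $|v^-|\le L$, an emission is nearly specular with probability at least some $p(L)>0$. Choose $0=L_0<L_1<\dots<L_{n_*}$ with
$$p(L_0)\cdots p(L_{m-1})L_m^2\ge n_*(n_*B+2).$$
Let $H(s)$ be large, and condition each emission in turn to be nearly specular. By Lemma 2 there is then a first $m<n_*$ with $|v_m^-|>L_m$. Some value of $m$ has probability at least $1/n_*$. For that $m$, the unconditioned probability of $|v_m^-|>L_m$ is at least $p(L_0)\cdots p(L_{m-1})/n_*$. Therefore
$$H(s_{n_*})-H(s)\le\Xi:=\sum_{m<n_*}|u_m|^2-\min\Big(\sum_{m\le n_*}|v_m^-|^2,\;L_{n_*}^2\Big),\qquad \mathbb E\,\Xi\le-2.$$
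The variable $|\Xi|$ has an exponential moment bounded uniformly in $s$. So $\mathbb Ee^{\theta\Xi}\le1-\theta$ for small $\theta$. The remaining bounds follow from the Gaussian tails of the emissions. ∎

## 4. States that avoid a target

Fix an open, scale-invariant set $O\subset\Sigma$, possibly empty. Exhaust it by increasing compact sets $K_m$, so that every compact subset of $O$ lies in one of them. For $x\in\Sigma_0$ or $x\in\mathcal X_0$, put
$$\varphi(x)=\sum_{m\ge1}2^{-m}\,\mathbb P_x(s_k\in K_m\text{ for some }0\le k\le m),$$
where $s_0$ is the first wall state.

Let $Z$ be the set of wall states and phase-space states that are limits of sequences $x^k$ with $\varphi(x^k)\to0$. These limits may have many contacts. The set $Z$ is closed and disjoint from $O$.

It is also scale-invariant. Indeed, scaling all velocities only changes time, and on bounded sets the scaled and unscaled emission densities are comparable. Consequently we may *freeze*:
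$$(i,q,w)\in Z\ \Longrightarrow\ (i,q,0)\in Z.\tag{4}$$

**Proposition 4.** Suppose $Z$ contains a wall state. Then $Z\supset\Sigma$. Moreover, there is a frozen $s^\circ\in\Sigma$ such that the pairs (final wall state, duration) of regular trajectories from $s^\circ$ have positive measure in $\Sigma\times\mathbb R_+$.

The proof occupies §§4–7, where we assume that $Z$ contains a wall state.

### Limit trajectories

A *rule* assigns to each emission a set of allowed velocities, depending measurably on the past.

**Lemma 5.** Let $x^k\to x$ with $\varphi(x^k)\to0$. Suppose the allowed sets of a rule have probabilities bounded below. Suppose also that, for large $k$, trajectories from $x^k$ obeying the rule on $[0,t]$ have bounded speed and boundedly many wall hits. Then a subsequence of such trajectories converges to a *limit trajectory*, whose wall states and whose states at non-event times all lie in $Z$.

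*Proof.* The rule is obeyed with probability bounded below. By the Markov property, $\mathbb E_{x^k}\varphi(s_m)\to0$ for each $m$. So we can select obeying trajectories along which $\varphi\to0$ uniformly on $[0,t]$. By §2(a) they have boundedly many events. Pass to a subsequence on which the list of events is constant and all times and velocities converge. ∎

A limit trajectory is piecewise linear. Several events may occur, in a definite order, at one instant, and collisions may have zero impulse.

We will use the following rule near a configuration $q^0$, with $0<\eta\le1$:
$$u=v^{\rm tan}+\eta\nu+2\beta\xi+e,\qquad|e|\le\delta.\tag{5}$$
In the *plain* rule, $\beta=0$. In the *boosted* rule, $\beta=1$ if $|v^{\rm tan}|<1$ and $\beta=0$ otherwise. Here $\xi$ is a unit tangent vector with $X_i\cdot\xi\ge\gamma$, where $i$ is the emitted ball. It exists after perturbing $X$ and decreasing $\gamma$ and $r$.

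We may also require $u$ to stay at distance $\delta'\ll\delta$ from $N$ given lines depending on the past. The allowed sets still have probability bounded below.

**Lemma 6.** Suppose a set of balls does not interact with the others, starts near $q^0$ with speed at most $b$, and obeys (5), with $\delta$ small in terms of $\eta$ and $b$. Put $B=b+5/\gamma$. Up to time $r/2B$ its speed is at most $B$, and it makes at most $4B/\gamma\eta$ wall hits.

*Proof.* Argue by induction over the events. At a wall hit, $X\cdot\Delta v\ge\gamma\eta/2+2\gamma\beta$ and $\Delta|v|^2\le2\eta+9\beta$. So at every event
$$\Delta|v|^2\le(5/\gamma)\,X\cdot\Delta v.\tag{6}$$
Summing (6) gives $|v|\le|v(0)|+5/\gamma$. The total increase of $X\cdot v$ is at most $2B$, which bounds the number of hits. ∎

**Lemma 7.** Let $x\in Z$. Suppose a set $D$ of balls, not including a ball about to be emitted, is at rest. Suppose the others follow a regular trajectory without touching $D$. Then the wall states of this trajectory, and its states at non-event times, lie in $Z$.

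*Proof.* Require the emissions outside $D$ to be within $\varepsilon$ of the prescribed ones. Let $D$ obey the plain rule with $\eta=1$, with all velocities scaled by $\varepsilon$. By Lemma 6, $D$ has speed $O(\varepsilon)$ and boundedly many wall hits. Apply Lemma 5, let $\varepsilon\to0$, and use that $Z$ is closed. ∎

**Lemma 8.** $Z$ contains a frozen state $(c,q,0)$ in which $c$ touches no other ball.

*Proof.* Suppose not. Take a frozen state in $Z$ with the fewest pair contacts. Decrease $r$ so that no new pair contact occurs within distance $r$. Apply Lemma 5 with the boosted rule and small $\eta$, keeping each emission away from the velocities of all other balls. The time interval of Lemma 6 does not depend on $\eta$.

Among the events at time $0$, consider the last one that changes a velocity. If it is a collision, the two balls leave with different velocities. If it is an emission, the emitted ball touches another ball, by our supposition and (4), and their velocities differ. In both cases a pair contact opens. Distances are convex in free flight, so no velocity changes until the next wall hit.

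It remains to see that this hit occurs within our time interval. Let $i$ be the last ball emitted at time $0$. It leaves with tangential speed at least $1/2$ and normal speed at most $2\eta$. By strict convexity, every ball $j$ touching it satisfies $(q_j-q_i)\cdot\nu(q_i)\ge c_0$, for a constant $c_0>0$. So each later impulse on $i$ lowers its normal velocity by a fixed fraction of that impulse.

Its final normal velocity is nonnegative, so these impulses total $O(\eta)$. Thus $i$ moves almost tangentially, and a wall hit occurs within time $O(\eta)$. Freezing at the first such hit gives a state of $Z$ with fewer pair contacts, a contradiction. ∎

## 5. A control system

Among the states of Lemma 8, fix one with the **fewest contacts of all kinds**. Let $D$ be the set of balls other than $c$ that have a contact, and let $A$ be the set of the remaining balls.

Let $\mathcal E$ consist of the wall states in which $D$ rests at these positions, the ball $c$ about to be emitted belongs to $A$, and the only contact involving $A$ is $y=q_c\in\partial\Omega$. We call $c$ the *marker*. We write the state as $(c,y,z)$, where $z$ lists the positions and velocities of $A\setminus\{c\}$. A wall point or a chord of $\Omega$ is *free* if its distance from every centre other than the marker's exceeds $a$.

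In an *admissible path*, $D$ rests and the marker sits on the wall. The other balls follow a regular trajectory without touching $D$ or the marker. Finitely many of the following operations are allowed.

- **Jump.** The marker moves to the other end of a free chord.
- **Kick.** Suppose a chord from $y$ is tangent, at an interior point $p$, to the sphere of radius $a$ about $q_j$, and is at distance greater than $a$ from the remaining centres. We then say that a kick on $j$ is *available*, with direction $n=(q_j-p)/a$. If $j\in A$, we may add $In$ to $v_j$, for any $I>0$.
- **Swap.** When a ball hits the wall, it may become the marker. The old marker is then emitted with any inward velocity.

Events and operations occur at distinct interior times, a swap counting as one event.

**Lemma 9.** Each admissible path is realised by a regular trajectory of $A$ with the same endpoints and duration. Hence admissible paths preserve $Z\cap\mathcal E$.

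*Proof.* A sitting marker is realised by a zigzag along very short chords, which can return to $y$ at prescribed times. A jump is a very fast flight.

For a kick, let $\tau$ be the direction of the chord. Let $c$ arrive at $p$ at the prescribed time with velocity
$$\Lambda\tau+(v_j\cdot n+I)\,n,$$
where $\Lambda$ is large. The collision gives $j$ exactly the impulse $In$. The flight starts and ends within $O(1/\Lambda)$ of the ends of the chord. The marker then returns along a parallel free chord, displaced slightly in the direction $-n$. Now apply Lemma 7. ∎

By closedness, instantaneous jumps also preserve $Z\cap\mathcal E$. The next lemma shows that $D$ is essentially never touched.

**Lemma 10.** Let $j\in D$.

(a) No kick on $j$ is available in a state of $Z\cap\mathcal E$.

(b) Suppose free flight from a state of $Z\cap\mathcal E$ leads to a non-grazing collision of a non-marker ball $l$ with $j$, with no other new contact. Put $n=(q_j-q_l)/a$. Then $(n,v_l)$ belongs to a fixed null set.

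*Proof.* Let $S\subset D$ be the component of $j$ in the graph of pair contacts, and let $g=\sum_{k\in S}(q_k-q_j)$. We exclude the direction $n$ for which $g$ is a positive multiple of $n$. In (a) this is done by perturbing the chord.

We use the plain rule with $\eta=1$. We also require that, after each emission in $S$, the total momentum of $S$ is at distance at least $\delta'$ from $\mathbb Rn$.

*Construction for (b).* The state at the collision instant is in $Z$. Let $D\cup\{l\}$ obey the rule, and let the marker zigzag within $\varepsilon$ of $y$, hitting the wall at time intervals at most $\varepsilon$. Apply Lemma 5 and let $\varepsilon\to0$. The number of events of $D\cup\{l\}$ is bounded independently of $\varepsilon$ and $\delta$. We get a limit trajectory with $(c,q(t),0)\in Z$ for all small $t$.

We check that $l$ and $j$ separate. The events at time $0$ neither change nor depend on the component $v_l^\perp$ orthogonal to $n$. If all errors $e$ vanished, the resulting velocity of $j$ would be determined by $n$, by $v_l\cdot n$ and by the list of events. There are countably many lists. We exclude the null set where $v_l^\perp$ equals the orthogonal component of one of these velocities. The number of events is bounded and each acts in a 1-Lipschitz way. So for small $\delta$, the balls $l$ and $j$ leave time $0$ with different velocities.

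*Construction for (a).* By Lemma 7, $Z$ contains a state with $c$ at $p$, with velocity $\Lambda\tau+n$, and with $D$ at rest. Let $D$ obey the rule. Let $\tilde v$ be the velocity vector of $D\cup\{c\}$ with $\Lambda\tau$ subtracted from $v_c$.

While $\tilde v$ stays bounded, $c$ stays within $O(1/\Lambda)$ of the chord. It can collide only with $j$, and only at times $O(\Lambda^{-2})$, with normal $n+O(1/\Lambda)$. Moreover $\tau\cdot(q_c-q_j)$ increases, from a value that tends to $0$ along the sequence in Lemma 5. So such a collision, with impulse $I$, raises $|\tilde v|^2$ by at most $o(1)I$. Hence (6) holds for $\tilde v$, which therefore stays bounded independently of $\Lambda$.

When $c$ reaches the wall, let it zigzag there as before. Apply Lemma 5 and let $\Lambda\to\infty$. Again $(c,q(t),0)\in Z$ for small $t$, with $c$ touching no ball.

*Contradiction in both cases.* At time $0$, the set $S$ receives from outside only wall impulses and nonnegative multiples of $n$ applied to $j$. By minimality of the number of contacts, all contacts of $S$ persist for small $t>0$. So $S$ has a common velocity, which is zero if $S$ touches the wall.

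Suppose $S$ has an emission at time $0$. After the last one its momentum is outside $\mathbb Rn$, and it remains so. Thus $S$ is not at rest, a contradiction.

Otherwise the common velocity is $\alpha n$ with $\alpha>0$. So $S$ has no wall contact, $|S|\ge2$, and some internal collision has nonzero impulse. Summing over internal collisions, with impulses $I$ and unit normals $n'$, gives
$$\alpha\,g\otimes n=\sum_{k\in S}(q_k-q_j)\otimes v_k=a\sum I\,n'\otimes n'.$$
The right side is symmetric, positive semidefinite and nonzero. So $g$ is a positive multiple of $n$, which we excluded. ∎

## 6. Every ball that can be touched can be controlled

The *parameters* of an admissible path are its emission velocities, the times and impulse vectors of its kicks, the marker positions at its swaps, and its duration. These parameters, the initial state and the final marker position can all be perturbed independently, by inserting short jumps. In particular the impulse vector $In$ ranges over an open subset of $\mathbb R^d$. The final value of $z$ is a smooth function $\Psi$ of the parameters.

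Each admissible path also defines a **local diffeomorphism** $\Phi$ from initial to final values of $z$, realised by nearby admissible paths. To construct it, keep the kicks and the duration fixed. Perturb each emission by the perturbation of the incoming velocity. At a swap, let the position of the old marker depend on the hitting point through a local diffeomorphism of $\partial\Omega$. Every step is then locally invertible.

For a frozen $s\in Z\cap\mathcal E$, let $m(s)$ be the largest rank of $d\Psi$ over admissible paths from $s$. Put $m_0=\min_s m(s)$.

Take a path of rank $m_0$ from a minimiser. By the constant rank theorem, nearby paths with the same final marker position end on an $m_0$-dimensional manifold $M$ in $z$-space. We call $M$ a *sheet*. Sheets lie in $Z$. The scaling $S_\lambda(q,v)=(q,\lambda v)$ maps sheets to sheets.

Continue a sheet from $z\in M$ along any admissible path, with maps $\Psi$ and $\Phi$. The concatenation has rank at most $m_0$, and its endpoints include $\Phi(M)$. So $\Phi(M)$ is locally a sheet, and
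$$\operatorname{range}d\Psi\subset d\Phi(T_zM).\tag{7}$$

Let $E_j$ be the $2d$-dimensional space of variations of $(q_j,v_j)$. Two consequences of (7) are used below.

- **(S1)** The free-flight vector $(v,0)$ is tangent to $M$. This follows by varying the duration.
- **(S2)** If a kick on $j$ is available at $z$, then $E_j\subset T_zM$. Indeed, the impulse vectors of two kicks at different times generate $E_j$, and the corresponding $d\Phi$ preserves $E_j$.

Put $V(z)=\{b:(0,b)\in T_zM\}$, and let $Q(z)$ be the projection of $T_zM$ to positions.

**Lemma 11.** $V(z)$ depends only on the configuration, including the marker, and not on the velocities.

*Proof.* As $\lambda\to0$, the spaces $S_\lambda T_zM$ converge to $Q(z)\times V(z)$, which has dimension $m_0$. By (4), the frozen state with the same configuration lies in $Z$. So it has an admissible path of rank at least $m_0$. Fix one, with maps $\Psi$ and $\Phi$.

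For small $\lambda$ this path perturbs to a path from $S_\lambda z$. Apply (7) and let $\lambda\to0$:
$$\operatorname{range}d\Psi\subset d\Phi\big(Q(z)\times V(z)\big).$$
By dimension this is an equality. It determines $V(z)$ from the frozen state alone. ∎

Let $k_0$ be the least value of $\dim V$ over all points of all sheets.

**Lemma 12.** Suppose a sheet, continued by free flight, reaches an admissible collision of $l$ and $j$ at $z_0$. Suppose $E_l$ is everywhere tangent to it and $\dim V(z_0)\le k_0$. Then $E_j$ is tangent to it near $z_0$.

*Proof.* Let $M^-$ be the sheet, extended past contact by free flight. Let $M^+$ be the outgoing sheet, extended backwards in the same way. Write $V^\pm$ for their spaces $V$. At contact, the collision is $(q,v)\mapsto(q,\mathsf Rv)$, where $\mathsf R$ exchanges the components of $v_l$ and $v_j$ along $n=(q_j-q_l)/a$. So $V^+=\mathsf RV^-$ at contact.

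The dimension of $V^+$ is upper semicontinuous, and it is at least $k_0$ where $|q_l-q_j|>a$. Hence, near the collision, it equals $k_0$ on the closed half $\{|q_l-q_j|\ge a\}$ of $M^+$. The orthogonal projection $\Pi$ onto $(V^+)^\perp$ is smooth on that half.

In the open half, Lemma 11 shows that $\Pi$ depends only on $q$. So $M^+$ has locally the form
$$\{(q,v):q\in C,\ \Pi(q)v=h(q)\}$$
for a manifold $C$. By (S1), $v\in T_qC$ and $(\partial_v\Pi)v=\partial_vh$. Replace $v$ by $v+\sigma b$ with $b\in V^+$. We find $b\in T_qC$, and the coefficient of $\sigma^2$ gives $(\partial_b\Pi)b=0$. Equivalently,
$$(\partial_\xi\Pi)\,b=0\quad\text{whenever $\xi\in TM^+$ has position part }b\in V^+.\tag{8}$$
These vectors $\xi$ form a bundle of constant rank $2k_0$ on the closed half. So (8) also holds at contact.

Start at a contact point and move $q_l$ with unit speed along a great circle about $q_j$. Keep all other incoming coordinates fixed. This curve lies in $M^-$, and its image lies in $M^+$. Its position derivative $b(\sigma)$ belongs to $V^-$ and is fixed by $\mathsf R$, so $b(\sigma)\in V^+$.

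Differentiating $\Pi b=0$ and using (8) gives $b'(0)\in V^+$. But $b'(0)$ is the vector $n/a$ in the coordinates of $l$. Applying $\mathsf R$, the vector $n$ in the coordinates of $j$ belongs to $V^-$.

Since $M^-$ is locally invariant under translations in $E_l$, the space $V^-$ does not depend on $q_l$. Varying $q_l$ makes $n$ range over an open part of the sphere. So all variations of $v_j$ are tangent to $M^-$ near $z_0$. Their Lie brackets with the tangent field $(v,0)$ give all variations of $q_j$. ∎

Among sheet points with $\dim V=k_0$, choose $z^\circ\in M$ for which the set $\{j:E_j\subset T_{z^\circ}M\}$ is smallest. By semicontinuity this set is constant near $z^\circ$. Let $F$ be this set together with the marker, and let $s^\circ$ be the state obtained by freezing $z^\circ$. Then
$$m_0\ge2d(|F|-1).\tag{9}$$

**Lemma 13.** No admissible path from $s^\circ$ kicks or hits a ball of $A\setminus F$.

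*Proof.* Suppose one does. Consider the first such event, and let $j\notin F$ be the ball concerned. Perturb the path to start at $S_\lambda z^\circ$, with $\lambda$ small.

Before this event, $\Phi$ is the product of a local diffeomorphism in the coordinates of $F$ and free flight in the others. So the transported sheet is tangent to $E_l$ for every non-marker $l\in F$, and is not tangent to $E_j$. By (S2) the event is not a kick.

It is therefore a collision with some $l\in F$. Let $Q'\times V'$ be the part of $Q(z^\circ)\times V(z^\circ)$ outside $F$. As $\lambda\to0$, the corresponding part of the tangent space at the collision time $t$ tends to
$$\{(b+tb',b'):b\in Q',\ b'\in V'\}.$$
The vectors in this space with zero position part span at most $\dim V'$ dimensions. So $\dim V\le k_0$ at the collision for small $\lambda$. Lemma 12 gives a contradiction. ∎

## 7. Proof of Proposition 4

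Call the balls outside $F$, resting at their positions in $s^\circ$, *obstacles*. Let $\mathcal E_F\subset\mathcal E$ be the set of states with these obstacles and with marker in $F$. Let $Y$ be the closure in $\mathcal E_F$ of the endpoints of admissible paths from $s^\circ$, and let $Y^\circ$ be its interior.

Then $Y\subset Z$. The set $Y$ is invariant under scaling, freezing, admissible paths, and instantaneous jumps and kicks. Since the maps $\Phi$ are local diffeomorphisms, paths, jumps and kicks also preserve $Y^\circ$. By stability of paths, Lemma 13 holds from every point of $Y$. Together with Lemma 10 this gives:

**(∗)** In $Y$, no kick on an obstacle is available, and single non-grazing collisions with obstacles occur only for a null set of collision data.

**Lemma 14.** An admissible path in $\mathcal E_F$ that ends in $Y^\circ$ starts in $Y^\circ$.

*Proof.* Fix the marker $c$ at $y$. Let $K=[y,y']$ be a chord, or the single point $y$, at distance greater than $a$ from the obstacles. Consider the auxiliary billiard in which the balls of $F\setminus\{c\}$ collide elastically, and reflect specularly from the wall, from the obstacles and from the $a$-neighbourhood of $K$. It preserves energy and Liouville measure, and almost all its trajectories are regular [CFS].

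We claim that almost every trajectory starting in $Y_K=\{z:(c,y,z)\in Y\}$ stays in $Y_K$. By (∗) it meets no obstacle. A reflection from the cylindrical part around $K$ is a kick.

A reflection of $j$ from the sphere about $y$ is a limit of kicks, as follows. We may assume that the normal differs from $\nu(y)$. Just before contact, the tangent segments from $y$ to the sphere of radius $a$ about $q_j$ have small length $\ell$. Since $d\ge3$, one of them has a direction $\tau$ with $\tau\cdot\nu(y)=\sqrt\ell$. The chord in that direction has length of order $\sqrt\ell$, so it contains the point of tangency and misses the other balls. Thus a kick is available, and its direction tends to the collision normal as $\ell\to0$. For the end $y'$, first jump along $K$ and afterwards jump back. This proves the claim.

Energy sublevel sets have finite measure, so $Y_K$ is also backward invariant up to a null set. Since $Y$ is closed, a regular trajectory of this billiard that ends in $Y^\circ$ starts in $Y^\circ$.

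We now undo each piece of an admissible path.

- *Flights and collisions.* Use the billiard with $K=\{y\}$.
- *Jumps.* Jump back.
- *Wall hits.* Suppose one outgoing velocity gives a state in $Y^\circ$. Then so does its specular preimage. Going forward, so does every outgoing velocity. Going backward again, so does every incoming velocity.
- *Swaps.* Argue in the same way, using the reverse swap in the forward step.
- *Kicks.* Let $z_\sigma$ be the state with $v_j\cdot n=\sigma$, all else being fixed. Further kicks give $z_\sigma\in Y^\circ$ for all large $\sigma$. Undoing a reflection from the chord gives $z_{-\sigma}\in Y^\circ$. A kick from $z_{-\sigma}$ reaches the state before the original kick. ∎

By (9), every frozen state of $Y$ has an admissible path of full rank in $\mathcal E_F$. This path ends in $Y^\circ$, so the frozen state lies in $Y^\circ$. By scaling and freezing, $Y$ consists of **all velocities** over a set $\mathcal Y$ of configurations that is open and closed among the configurations of $\mathcal E_F$.

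Let $\mathcal W\subset\partial(\Omega^F)$ be the set of configurations of $F$ alone, with no pair contact and at least one ball on the wall. It is a topological manifold. Let $\mathcal W_0$ be the component containing $s^\circ$ of the part of $\mathcal W$ that stays clear of the obstacles.

Near a configuration with exactly two balls on the wall, a swap leads from either face of $\mathcal W_0$ to the other. Configurations with at least three balls on the wall have codimension two and do not disconnect $\mathcal W_0$. Therefore
$$\mathcal Y\text{ contains every configuration of $\mathcal W_0$ with exactly one ball on the wall.}\tag{10}$$

**Lemma 15.** Let $y_*\in\partial\Omega$ be at distance $a$ from an obstacle and at distance greater than $a$ from $F\setminus\{c\}$. If the marker is at a free point $y_1$ close enough to $y_*$, then after some jumps a kick on an obstacle is available.

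*Proof.* Let $y$ be a non-free wall point nearest to $y_1$. By Lagrange multipliers, every obstacle centre $q_k$ at distance $a$ from $y$ lies in the plane
$$\mathcal P=y+\operatorname{span}(\nu(y),\,y_1-y).$$
Choose a unit vector $\tau$ orthogonal to $\mathcal P$. For $p\in\mathcal P\cap\Omega$ near $y$, the chord through $p$ in direction $\tau$ lies near $y$. Its distance from each such $q_k$ is $|p-q_k|$, attained only at $p$.

The marker can reach, by short jumps, every wall point closer to $y_1$ than $y$ is. Start $p$ next to such a point of $\mathcal P$, close to $y$. Move $p$ within $\mathcal P\cap\Omega$, staying near $y$, into one of the discs $|p-q_k|<a$. Avoid the finitely many intersections of their boundary circles, and stop at the first circle met.

The ends of the chord remain free, so the marker can follow one of them. The final chord is tangent to exactly one sphere. ∎

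**There are no obstacles.** Suppose there is one.

First let $|F|=1$. If some wall point is not free, move the marker towards it and apply Lemma 15. Otherwise the closed balls of radius $a$ about the obstacles lie inside $\Omega$. A generic supporting hyperplane of their union then contains a chord tangent to exactly one of them, and the marker can reach an end of this chord. Both cases contradict (∗).

Now let $|F|\ge2$. By (F), the balls of $F$, with the others ignored, can be moved without pair contacts until some $l\in F$ overlaps an obstacle. Indeed, take a path in $\mathcal C$ that starts near $s^\circ$ and exchanges $l$ with that obstacle, and delete the balls outside $F$. Extend this path by dilating about $q_l$ until some ball is on the wall.

Next dilate each configuration of the path about its centre of mass, until a ball is on the wall. This operation is continuous, does not decrease pair distances, and fixes $\mathcal W$. We obtain a path in $\mathcal W$ from $s^\circ$ to an overlap. Let $q^*$ be its first point touching an obstacle. By (10), $\mathcal Y$ has configurations arbitrarily near $q^*$, and we may take them all with the same marker.

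If that marker touches an obstacle in $q^*$, Lemma 15 contradicts (∗). Otherwise a non-marker ball is arbitrarily close to an obstacle. Since $Y$ contains all velocities over an open set of such configurations, it produces collisions with an obstacle for a set of data of positive measure. This again contradicts (∗).

Hence $F$ consists of all the balls, and $s^\circ\in\Sigma$. The same dilation shows that $\mathcal W\cap\overline{\mathcal C}$ is connected. So (10) gives $Z\supset Y=\Sigma$.

Finally, by (9) and Lemma 9, regular trajectories from $s^\circ$ reach every point of a nonempty open subset of $\Sigma$. By waiting at the start, they reach each such point with every sufficiently large duration. This proves Proposition 4. ∎

## 8. Proof of the theorem

**Smoothing.** Apply Proposition 4 with $O=\emptyset$, so that $Z\supset\Sigma_0$. Regular trajectories from $s^\circ$ form countably many smooth families. By Sard's theorem, at one of them the map from emission velocities to (final wall state, duration) is a submersion. Let $n_1$ be its number of wall hits after time $0$.

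Write $t_n$ for the time of the $n$-th hit. The implicit function theorem gives a neighbourhood $U$ of $s^\circ$, a nonempty bounded open set $U'\subset\Sigma$, an interval $J\subset(0,\infty)$ and $c_1>0$ such that
$$\mathbb P_s\big((s_{n_1},t_{n_1})\in\cdot\,\big)\ge c_1\,\mathrm{Leb}|_{U'\times J}\qquad(s\in U\cap\Sigma_0).\tag{11}$$
Moreover each point of $U'$ is reached from $s^\circ$ by a regular trajectory with $n_1$ hits.

**Uniform access.** Now take
$$O=\{(i,q,-\lambda w):(i,q,w)\in U',\ \lambda>0\}.$$
By time reversal and scaling, each point of $O$ leads to $s^\circ$ along a regular trajectory with $n_1$ hits. Appending a closed polygon of short chords gives any number $k\ge n_1+2$ of hits. By stability, $P^k(\cdot,U)$ is bounded below on $K\cap\Sigma_0$ for every compact $K\subset O$.

Since $Z\cap O=\emptyset$, Proposition 4 shows that $Z$ contains no wall state. The set $\{H\le h\}$ is compact in $\overline\Sigma$, so $\varphi$ is bounded below on $\{H\le h\}\cap\Sigma_0$. Thus, for some $m$, the chain started there visits $K_m$ within $m$ steps with probability bounded below. With (11), for every $h$ and all large $k$,
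$$P^k(s,\cdot)\ge c_{h,k}\,\mathrm{Leb}|_{U'}\qquad(s\in\Sigma_0,\ H(s)\le h),\tag{12}$$
where $c_{h,k}>0$.

**The wall chain.** We use Harris' theorem in the following form [HM]. Suppose a Markov kernel $\mathsf Q$ satisfies $\mathsf Q\mathcal V\le\zeta\mathcal V+b$ with $\zeta<1$. Suppose it dominates a fixed nonzero measure on $\{\mathcal V\le h'\}$ for some $h'>2b/(1-\zeta)$. Then it has a unique invariant probability, which attracts geometrically in $\mathcal V$-weighted total variation.

By Proposition 3, the first condition holds for $P^k$, with the same constants for all multiples $k$ of $n_*$. By (12), the second holds for large $k$. So $P$ has a unique invariant probability $\pi$, with $\int\mathcal V\,d\pi<\infty$, and
$$\|P^n(s,\cdot)-\pi\|_{\rm TV}\le C\rho^ne^{\theta H(s)}\qquad\text{for some }\rho<1.$$
This is statement 4.

If $\pi(B)=0$, there is an $s$ with $P^n(s,B)=0$ for all $n$. By §2(c) the same holds for the chain with constant temperature. Its convergence then gives $\pi_{\rm eq}(B)=0$. The converse is symmetric, so $\pi$ and $\pi_{\rm eq}$ are equivalent.

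**Continuous time.** Split the chain using (11), in the last $n_1$ steps of each block of $k$ steps. At a success, the new wall state is uniform on $U'$ and the duration of those steps is uniform on $J$. These two variables are independent of each other and of the earlier history. The successes are therefore regeneration times for the continuous-time process.

By the drift inequality and uniform access, successes occur almost surely, and the number of steps in a cycle has finite mean. By §2(b), the duration of a cycle has finite mean too. The durations are independent, identically distributed and positive, so their sum diverges. With §2(a), this proves statement 1.

The cycle duration has a density, since it contains an independent uniform summand. A regenerative process whose cycle length has a density and a finite mean converges in total variation to a limit independent of the initial delay [As, Cor. VI.1.4]. This limit $\mu$ is stationary, and it is the only stationary probability on $\mathcal X_0$. This gives statement 3 and uniqueness.

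The ergodic theorem for the wall chain identifies the limit as
$$\mu(B)=\frac1{\mathbb E_\pi t_1}\,\mathbb E_\pi\int_0^{t_1}\mathbf 1_B(q(t),v(t))\,dt.$$
For constant $T$ this is the Gibbs measure. Since $\pi$ is equivalent to $\pi_{\rm eq}$, the measure $\mu$ is equivalent to Lebesgue measure. Finally, during the flight $|v|^2=H+|u|^2$ and $t_1\le2R\sqrt N/|u|$. So $\int\mathcal V\,d\pi<\infty$ gives the Gaussian moment, which completes statement 2. ∎
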